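\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cstr}[thm]{Construction}
\newtheorem*{defn*}{Definition}
\newtheorem*{quest*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\CAT}{{\rm CAT(0)}}

\begin{document}

\title{Uncolourable cubulated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a compact non-positively curved square complex whose universal cover does not embed isometrically in any finite product of trees. This settles the cocompact case of a question of Chepoi, Haglund, Niblo and Sageev.

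We then make the obstruction intrinsic to a group. There is a cocompactly cubulated group that neither acts properly on, nor is quasi-isometric to, any $\CAT$ cube complex embedding isometrically in a finite product of trees. None of its coarse median structures embeds in a finite product of hyperbolic spaces.
\end{abstract}

\maketitle

\section{Introduction}

Products of trees are the simplest $\CAT$ cube complexes, and many others can be studied by embedding them in such products. The standard complexes of right-angled Artin and Coxeter groups embed isometrically in finite products of trees \cite{DJ}. So do the universal covers of virtually special compact cube complexes \cite{HW}, and hence all cocompact cubulations of hyperbolic groups \cite{Agol}. Lattices in products of trees are usually far from special, but for them there is nothing to prove.

Chepoi, Haglund, Niblo and Sageev independently asked whether every $\CAT$ cube complex of bounded degree has such an embedding. Chepoi and Hagen gave a $5$--dimensional counterexample \cite{CH}, building on \cite{Chepoi} and on Burling's families of boxes \cite{Burling}. Their complex is assembled from finite pieces of increasing complexity and does not come from a group. The cases of interest to group theory are the following.
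\begin{enumerate}
\item Does every $\CAT$ cube complex with a proper cocompact group action embed isometrically in a finite product of trees?
\item If not, does every cocompactly cubulated group at least act properly on \emph{some} cube complex that does? Is it quasi-isometric to one?
\end{enumerate}
We answer all of these questions in the negative. Products carry the $\ell_1$--metric throughout, and the questions are then about colouring hyperplanes.

\begin{defn*}
The \emph{crossing graph} $\Delta(Y)$ of a $\CAT$ cube complex $Y$ has a vertex for each hyperplane and an edge for each pair of transverse hyperplanes. We write $\chi(Y)$ for its chromatic number, and call $Y$ \emph{finitely colourable} if $\chi(Y)$ is finite.
\end{defn*}

The vertex set of $Y$ embeds isometrically in a product of $n$ trees exactly when $\chi(Y)\leq n$; see \cite{CH} and Corollary~\ref{embedding colours}.

\subsection{Square complexes}

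Question~(1) already has a negative answer in dimension $2$, the least possible.

\begin{thmintro}\label{complex intro}
There is a non-positively curved square complex $Z$, with $1$ vertex, $11$ edges and $19$ squares, whose universal cover $\wt Z$ is not finitely colourable. In particular, $\wt Z$ does not embed isometrically in any finite product of $\R$--trees.
\end{thmintro}

We must point out a conflict with the literature. Theorem~1 of \cite{CH}, as published, asserts that all $\CAT$ square complexes of bounded degree are finitely colourable. Theorem~\ref{complex intro} contradicts this, and its short proof is given in full in Section~\ref{complex sect}. We recall reports of a gap in that part of \cite{CH}, and of bounded-degree square counterexamples due to Davies and Petyt. We have not been able to consult these, and we claim no priority for the bounded-degree statement. The point of Theorem~\ref{complex intro} is the cocompact action.

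Colourings of hyperplanes also arise in concurrency theory, as \emph{nice labellings} of event structures. Chepoi found an event structure of bounded degree with no finite nice labelling \cite{Chepoi}. Chalopin and Chepoi disproved Thiagarajan's conjecture by finding a regular event structure with no \emph{regular} nice labelling \cite{CC}. The complex $Z$ gives a common strengthening.

\begin{corintro}\label{events intro}
There is a regular event structure, with no three pairwise concurrent events, that has no finite nice labelling at all.
\end{corintro}

\subsection{Groups}

A group generally has many cubulations, so a single bad one says little about it. Shepherd's cubulation with no factor system \cite{Shepherd} illustrates this: the group in his first example also acts geometrically on a product of two trees. Even the coarse median structure of a cubulated group can be far from unique \cite{Mangioni}.

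To deal with this, we follow the central idea of Fioravanti, Levcovitz and Sageev \cite{FLS}. They showed that the pattern of commuting subgroups in a group can dictate the geometry of \emph{all} of its cocompact cubulations, and used this to prove that many right-angled groups have a unique cubical coarse median structure. We use the idea in the opposite direction. We start from a complex with a pathological crossing graph and turn that graph into a pattern of commuting subgroups, which no other model of the group can then avoid.

A finite product of geodesic hyperbolic spaces has a coarse median, given in each coordinate by the centre of a triangle. In the terminology of \cite{FLS}, a subset $A$ is \emph{quasi-submedian} if medians of triples in $A$ stay at bounded distance from $A$.

\begin{thmintro}\label{group intro}
There is a compact non-positively curved square complex whose fundamental group $G$ has the following properties.
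\begin{enumerate}
\item No finite-index subgroup of $G$ acts properly on a finitely colourable $\CAT$ cube complex, cocompactly or otherwise.
\item No asymptotic cone of $G$ is homeomorphic to a closed median subalgebra of a finite product of complete $\R$--trees.
\item No quasi-isometric embedding of $G$ in a finite product of hyperbolic spaces has quasi-submedian image.
\item No finite-index subgroup of $G$ acts on a finite product of hyperbolic spaces, factor by factor, with quasi-isometrically embedded orbits.
\end{enumerate}
\end{thmintro}

Item~(3) involves no group action. It says that no coarse median on $G$, equivariant or not, admits a quasi-median quasi-isometric embedding in a finite product of hyperbolic spaces. By contrast, mapping class groups and all other colourable hierarchically hyperbolic groups do admit such embeddings \cite{HP}. Item~(4) implies that $G$ fails property (QT) of \cite{BBF}.

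\begin{corintro}\label{qi intro}
The cocompactly cubulated group $G$ is not quasi-isometric to any finitely colourable $\CAT$ cube complex, nor to any colourable hierarchically hyperbolic group.
\end{corintro}

Our methods use the median structure of the image, and they leave the following open.

\begin{quest*}
Does $G$ admit a quasi-isometric embedding in a finite product of trees, if we ask for neither equivariance nor compatibility with medians?
\end{quest*}

\subsection{A word on the proofs}

There are four ingredients.
\begin{enumerate}
\item[(a)] In a suitable complete square complex, every directed horizontal path is parallel to a path with any prescribed labels (Lemma~\ref{relabelling}). So the label of an edge retains no information about its hyperplane. This is a lamplighter automaton of the kind studied in \cite{BDR}, viewed as a square complex as in \cite{Wise,GM}. Attaching extra cells to such a complex is an idea we take from \cite{Shepherd}.
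\item[(b)] Two copies of this complex and one extra square let us cross any terminal segment of a path by a new hyperplane, and then relabel so as to do it again (Lemma~\ref{moves}). Burling's argument \cite{Burling}, in the on-line form of \cite{KW}, then forces unboundedly many colours.
\item[(c)] Tripling all edges produces a free group for each hyperplane, and transverse hyperplanes give commuting free groups (Proposition~\ref{family exists}).
\item[(d)] Commuting free groups occupy transverse directions in every cubulation and in every median structure on an asymptotic cone. For cubulations, we use a centraliser argument in the spirit of \cite{FLS}. For cones, we use a rigidity theorem of Bowditch \cite{Bow18}; compare \cite{FS}. Chromatic numbers of commutation graphs were used as obstructions by Kim and Koberda \cite{KK}.
\end{enumerate}

\subsection{Structure of the paper}

Section~\ref{prelim sect} collects facts on medians and axes. Section~\ref{complex sect} proves Theorem~\ref{complex intro} and Corollary~\ref{events intro}. The group $G$ is constructed in Section~\ref{group sect}. Section~\ref{rigidity sect} proves Theorem~\ref{group intro} and Corollary~\ref{qi intro}.

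\section{Preliminaries}\label{prelim sect}

\subsection{Median morphisms to trees}

We use the combinatorial metric on the vertex set of a $\CAT$ cube complex, and write $m$ for all median operators. A \emph{median morphism} is a map that preserves $m$. Isometric embeddings between median metric spaces are median morphisms. A square complex is non-positively curved when its vertex links are simplicial graphs without triangles.

\begin{lem}\label{rectangle}
Let $A,B$ be median algebras, let $T$ be an $\R$--tree, and let $f\colon A\times B\to T$ be a median morphism. If $f(a,b)\neq f(a',b)$ for some $a,a'\in A$ and $b\in B$, then $f(a,\cdot)$ and $f(a',\cdot)$ are constant.
\end{lem}
\begin{proof}
Let $b'\in B$. The points $(a',b)$ and $(a,b')$ lie between $(a,b)$ and $(a',b')$, and vice versa. So the arcs $[f(a,b),f(a',b')]$ and $[f(a',b),f(a,b')]$ coincide, and they have the same endpoints. Since $f(a,b)\neq f(a',b)$, we get $f(a,b)=f(a,b')$ and $f(a',b)=f(a',b')$.
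\end{proof}

\begin{cor}\label{embedding colours}
If the vertex set of a $\CAT$ cube complex $Y$ embeds isometrically in a product of $n$ $\R$--trees, then $\chi(Y)\leq n$.
\end{cor}
\begin{proof}
Colour each hyperplane by a coordinate that separates the endpoints of one of its dual edges. Apply Lemma~\ref{rectangle} to the vertex sets of squares. It shows that this coordinate separates the endpoints of every dual edge, and that transverse hyperplanes receive different colours.
\end{proof}

Conversely, each colour class of hyperplanes is dual to a simplicial tree, and $Y^{(0)}$ embeds isometrically in the product of these trees.

\subsection{Axes}

An \emph{axis} for an automorphism $g$ of a $\CAT$ cube complex is a bi-infinite combinatorial geodesic along which $g$ translates nontrivially. Haglund showed that, after passing to the cubical subdivision, every automorphism fixes a vertex or has an axis \cite{Haglund}. No assumption on the dimension is needed.

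\begin{lem}\label{axes}
Let $g$ have an axis, and let $\mc W(g)$ be the set of hyperplanes crossing it.
\begin{enumerate}
\item The set $\mc W(g)$ does not depend on the axis. The centraliser of $g$ acts on $\mc W(g)$ through a virtually abelian group.
\item If $g$ stabilises a hyperplane $\mf h$, then $\mf h$ is transverse to all elements of $\mc W(g)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mf w$ cross an axis $\ell$. The hyperplanes $g^k\mf w$ are pairwise distinct, since they are dual to distinct edges of a geodesic. Fix a vertex $y\in\ell$ and let $x$ be any vertex. The hyperplane $\mf w$ separates $g^kx$ from $g^ky$ only if $g^{-k}\mf w$ separates $x$ from $y$, and this happens for finitely many $k$. Hence:
\begin{equation}\label{skewer}
\mf w \text{ separates } g^{-k}x \text{ from } g^kx \text{ for all large } k.
\end{equation}
Taking $x$ on another axis shows that $\mc W(g)$ is well defined. It is therefore preserved by the centraliser of $g$. Now $\langle g\rangle$ acts freely on $\mc W(g)$ with finitely many orbits, say $r$. The permutations of $\mc W(g)$ commuting with $g$ thus form a copy of $\Z^r\rtimes{\rm Sym}(r)$. This proves part~(1).

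For part~(2), let $e$ be an edge dual to $\mf h$. Applying \eqref{skewer} to both endpoints of $e$, we see that the edges $g^{-k}e$ and $g^ke$ lie on opposite sides of $\mf w$ for large $k$. Both are dual to $\mf h$, so $\mf h$ is transverse to $\mf w$.
\end{proof}

\subsection{Median spaces}

The \emph{rank} of a median algebra is the supremum of the integers $r$ such that it has a subalgebra isomorphic to $\{0,1\}^r$. An $\R$--tree is \emph{furry} if each of its points has valence at least $3$. Asymptotic cones of non-abelian free groups of finite rank are complete furry $\R$--trees.

We need the $2$--dimensional case of two results of Bowditch. The first follows from \cite[Theorems~2.2 and~2.3]{Bow13}, and the second is \cite[Proposition~4.8]{Bow18}.

\begin{thm}[Bowditch]\label{Bowditch}
\begin{enumerate}
\item[]
\item An asymptotic cone of a $\CAT$ square complex has no subset homeomorphic to $[0,1]^3$.
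\item Let $M$ be a complete median metric space of rank $2$, and let $D$ be a product of two complete furry $\R$--trees. Every continuous injective map $D\to M$ with closed image is a median morphism.
\end{enumerate}
\end{thm}

\section{An uncolourable square complex}\label{complex sect}

In this section, we prove Theorem~\ref{complex intro} and Corollary~\ref{events intro}. All edges are oriented. When we draw a square, its bottom and top sides point to the right, and its left and right sides point upwards.

\subsection{Relabelling paths}

Let $B$ be the square complex with one vertex, three \emph{horizontal} edges $h_u$ and three \emph{vertical} edges $v_s$, where $u,s\in\F_3$. For each pair $(u,s)$, it has one square with sides
\[ \text{bottom } h_u, \qquad \text{left } v_s, \qquad \text{top } h_{u+s}, \qquad \text{right } v_{u-s}. \]

\begin{lem}\label{relabelling}
\begin{enumerate}
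\item[]
\item The link of the vertex of $B$ is the complete bipartite graph on the six horizontal and the six vertical half-edges.
\item Let $U,U'$ be two words of length $N\geq 1$ in the letters $h_0,h_1,h_2$. There is an $N\times N$ grid of squares of $B$, with matching sides, whose bottom reads $U$ and whose top reads $U'$.
\end{enumerate}
\end{lem}
\begin{proof}
Any two of the linear forms $u$, $s$, $u+s$, $u-s$ on $\F_3^2$ are independent. So, for each of the four corners of a square, every choice of labels on the two adjacent sides occurs exactly once. This is part~(1).

For part~(2), identify a word $h_{u_0}\dots h_{u_{N-1}}$ with the element $U=\sum u_iz^i$ of the ring $R=\F_3[z]/(z^N)$. For each $s\in\F_3$, there is a unique row of squares with bottom $U$ and left side $v_s$. The indices of its vertical edges satisfy $s_0=s$ and $s_{i+1}=u_i-s_i$. Setting $S=\sum_{i<N}s_iz^i$, this gives $(1+z)S=s+zU$. The top of the row is therefore
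\[ U+S=\varphi U+\frac{s}{1+z}, \qquad\text{where}\qquad \varphi:=1+\frac{z}{1+z}. \]
If we pile up $N$ rows with left sides $v_{\sigma_1},\dots,v_{\sigma_N}$, the top of the resulting grid is
\[ \varphi^NU+\frac{1}{1+z}\sum_{j=1}^N\sigma_j\varphi^{N-j}. \]
The element $(\varphi-1)^j$ is the product of $z^j$ and a unit. Hence $1,\varphi,\dots,\varphi^{N-1}$ span $R$ over $\F_3$, and we can choose the $\sigma_j$ so that the top is $U'$.
\end{proof}

\subsection{The complex}

\begin{cstr}\label{Z cstr}
Take $B$ and a second copy $B'$, with edges $h'_u$ and $v'_s$. Glue them by identifying $h_0$ with $h_0'$, and set
\[ a:=h_1, \qquad b:=h_0=h_0', \qquad c:=h_1'. \]
Attach one \emph{extra square}, with bottom and top $a$, and with left and right sides $c$. The resulting complex $Z$ has $1$ vertex, $11$ edges and $19$ squares.
\end{cstr}

\begin{lem}\label{npc}
The complex $Z$ is non-positively curved.
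\end{lem}
\begin{proof}
Divide the vertices of the link into five classes, according to which of the following sets contains the corresponding edge of $Z$:
\[ \{b\},\qquad \{v_0,v_1,v_2\},\qquad \{h_1,h_2\},\qquad \{h_1',h_2'\},\qquad \{v_0',v_1',v_2'\}. \]
Order these classes cyclically. Corners of squares of $B$ join the second class to the first or third. Corners of squares of $B'$ join the fifth class to the fourth or first. The four corners of the extra square join four distinct pairs of vertices in the third and fourth classes.

Together with Lemma~\ref{relabelling}(1), this shows that the link has no loops or multiple edges. It also admits a graph homomorphism to a $5$--cycle, so it has no triangles.
\end{proof}

\subsection{Stacks}

Lift the labels and orientations of edges to the universal cover $\wt Z$.

\begin{defn}
A \emph{stack} is a sequence of hyperplanes $(\mf h_1,\dots,\mf h_k)$ of $\wt Z$, with $k\geq 0$, that are dual, in this order, to the edges of some directed path labelled $b^k$.
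\end{defn}

The path is not part of the data, and we will move it around freely.

\begin{lem}\label{moves}
\begin{enumerate}
\item[]
\item Every stack can be extended by appending one hyperplane.
\item Let $(\mf h_1,\dots,\mf h_{k+n})$ be a stack, with $k\geq 0$ and $n\geq 1$. There is a hyperplane $\mf w$, transverse to each of $\mf h_{k+1},\dots,\mf h_{k+n}$, such that $(\mf h_1,\dots,\mf h_k,\mf w)$ is a stack.
\end{enumerate}
\end{lem}
\begin{proof}
Part~(1) holds because every vertex has an outgoing edge labelled $b$.

For part~(2), let $\gamma$ be a path labelled $b^{k+n}$ that defines the stack. Lemma~\ref{relabelling}(2) gives a grid in $B$ with bottom $b^{k+n}$ and top $b^ka^n$. Lift this grid to $\wt Z$ so that its bottom is $\gamma$. The horizontal edges in any one column are dual to the same hyperplane. So the top of the lift is a directed path $\gamma'$, labelled $b^ka^n$, whose edges are dual to $\mf h_1,\dots,\mf h_{k+n}$ in this order.

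Let $x$ be the vertex of $\gamma'$ reached after $k$ edges. Let $e$ be the edge labelled $c$ that leaves $x$, and let $\mf w$ be its hyperplane. A row of $n$ copies of the extra square lifts to $\wt Z$ with left side $e$. Its bottom is the terminal segment of $\gamma'$ labelled $a^n$. Thus $\mf w$ is transverse to $\mf h_{k+1},\dots,\mf h_{k+n}$.

Finally, the first $k$ edges of $\gamma'$, followed by $e$, form a directed path labelled $b^kc$. This is a word in the horizontal edges of $B'$. Lemma~\ref{relabelling}(2), applied to $B'$, gives a grid with this path as its bottom and with top labelled $b^{k+1}$. Hence $(\mf h_1,\dots,\mf h_k,\mf w)$ is a stack.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{complex intro}]
By Lemma~\ref{npc} and Corollary~\ref{embedding colours}, it suffices to show that $\chi(\wt Z)$ is infinite. Colour the hyperplanes of $\wt Z$ so that transverse ones have different colours. We write concatenation of sequences as juxtaposition.

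\smallskip
{\bf Claim.} \emph{For each $r\geq 1$ and each stack $P$, there is a sequence $S$ such that $PS$ is a stack and at least $r$ colours appear in $S$.}

\smallskip
\emph{Proof of Claim.}
The case $r=1$ is Lemma~\ref{moves}(1). Suppose that the claim holds for $r$, for all stacks. Apply it first to $P$ and then to the resulting stack $PS$. We obtain a stack $PST$ such that at least $r$ colours appear in each of $S$ and $T$.

If at least $r+1$ colours appear in $ST$, we are done. Otherwise, the same $r$ colours appear in $S$ and in $T$. By Lemma~\ref{moves}(2), there is a hyperplane $\mf w$ that is transverse to all terms of $T$ and such that $PS\mf w$ is a stack. The colour of $\mf w$ does not appear in $T$, so it does not appear in $S$. Hence $r+1$ colours appear in $S\mf w$.
\hfill$\blacksquare$

\smallskip
Taking $P$ to be empty shows that the colouring uses infinitely many colours.
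\end{proof}

\begin{proof}[Proof of Corollary~\ref{events intro}]
Fix a vertex of $\wt Z$, and let $\wt Z^+$ be the subcomplex spanned by the vertices that can be reached from it along directed paths. The complex $Z$ is finite and non-positively curved, and opposite sides of its squares are oriented in the same way. By \cite{CC}, it follows that $\wt Z^+$ is the domain of a regular event structure. Its events are the hyperplanes of $\wt Z^+$, and two events are concurrent exactly when they cross in a square of $\wt Z^+$. No three events are pairwise concurrent, as the dimension is $2$.

A nice labelling gives distinct labels to concurrent events. In the proof of Lemma~\ref{moves}, every vertex that we used can be reached along a directed path from the initial vertex of $\gamma$. So the lemma and the above Claim hold within $\wt Z^+$, and infinitely many labels are required.
\end{proof}

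\section{From hyperplanes to subgroups}\label{group sect}

In this section, we construct the group $G$ of Theorem~\ref{group intro}. Its relevant feature is the following.

\begin{defn}
Let $\Lambda$ be a graph without isolated vertices. A \emph{$\Lambda$--family} in a finitely generated group $G$ is a collection of rank--$2$ free subgroups $F_p\leq G$, indexed by the vertices of $\Lambda$, with the following property. Whenever $p$ and $q$ are adjacent, $F_p$ and $F_q$ commute and generate an undistorted copy of $F_p\times F_q$.
\end{defn}

The quasi-isometry constants are allowed to depend on $p$ and $q$.

\begin{cstr}
Let $X$ be obtained from $Z$ as follows. Replace each edge $e$ by three edges $e^0,e^1,e^2$. Replace each square $Q$ by nine squares $Q^{ij}$, with $i,j\in\{0,1,2\}$. The sides of $Q^{ij}$ are copies of those of $Q$, with superscript $i$ on the bottom and top, and superscript $j$ on the left and right. Set $G:=\pi_1(X)$.
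\end{cstr}

The link of $X$ is obtained from that of $Z$ by tripling each vertex and replacing each edge by a copy of $K_{3,3}$. It is again simplicial and has no triangles. Thus $X$ is a compact non-positively curved square complex.

\begin{prop}\label{family exists}
The group $G$ contains a $\Delta(\wt Z)$--family.
\end{prop}
\begin{proof}
Every edge of $\wt Z$ lies in a square, so $\Delta(\wt Z)$ has no isolated vertices.

Apply the same tripling construction to $\wt Z$. The result $\widehat X$ is a connected covering space of $X$. We identify $\wt Z$ with the subcomplex of $\widehat X$ formed by the cells whose superscripts are all $0$, and we choose a basepoint in it. Since $\wt Z$ is simply connected, every loop in $\widehat X$ based at a vertex determines an element of $\pi_1(\widehat X)\leq G$: join that vertex to the basepoint by any path in $\wt Z$.

For an edge $e\subset\wt Z$, let $\Theta_e:=e^0\cup e^1\cup e^2$. Let $g_e^1,g_e^2\in G$ be the elements given by the loops $e^1(e^0)^{-1}$ and $e^2(e^0)^{-1}$, which freely generate $\pi_1(\Theta_e)$.

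Suppose that $e$ and $e'$ are the bottom and top of a square $Q\subset\wt Z$ with left side $f$. The squares $Q^{i0}$ and $Q^{00}$ give a homotopy
\[ e^i(e^0)^{-1}\simeq f^0\cdot (e')^i((e')^0)^{-1}\cdot(f^0)^{-1}, \]
so $g_e^i=g_{e'}^i$. The same argument applies to left and right sides. Hence the subgroup $\langle g_e^1,g_e^2\rangle$ depends only on the hyperplane $\mf h$ dual to $e$. We denote it by $F_{\mf h}$.

Now let $\mf h$ and $\mf k$ be transverse. Choose a square of $\wt Z$ with adjacent sides $e$ and $f$ dual to them. The nine copies of this square form a subcomplex $\Theta_e\times\Theta_f\subset\widehat X$. Its vertex links are copies of $K_{3,3}$. These are full subgraphs of the links of $\widehat X$, since any additional edge would create a triangle. So the map $\Theta_e\times\Theta_f\to X$ is a local isometry.

It follows that this map is $\pi_1$--injective and lifts to a convex embedding of universal covers. Therefore $F_{\mf h}$ and $F_{\mf k}$ are free of rank $2$, and they generate a copy of $F_{\mf h}\times F_{\mf k}$ that acts cocompactly on a convex subcomplex of $\wt X$. In particular, this subgroup is undistorted.
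\end{proof}

\section{Rigidity of commuting free subgroups}\label{rigidity sect}

Throughout this section, $G$ is any finitely generated group with a $\Lambda$--family $(F_p)$. We show that the chromatic number $\chi(\Lambda)$ is a lower bound for the number of colours, or factors, in each of the situations of Theorem~\ref{group intro}.

\subsection{Other cubulations}

Recall from the de Bruijn--Erd\H os theorem that a graph is $n$--colourable if all its finite subgraphs are.

\begin{prop}\label{cubulations}
Suppose that a finite-index subgroup $H\leq G$ acts on a $\CAT$ cube complex $Y$ with finite vertex-stabilisers. Then every finite subgraph of $\Lambda$ admits a graph homomorphism to $\Delta(Y)$. In particular, if $\chi(Y)\leq n$, then $\chi(\Lambda)\leq n$.
\end{prop}
\begin{proof}
The crossing graph of the cubical subdivision of $Y$ maps homomorphically to $\Delta(Y)$, and vertex-stabilisers in the subdivision are still finite. So we can assume that all infinite-order elements of $H$ have axes.

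Let $p_1,\dots,p_k$ be distinct vertices of $\Lambda$. We inductively choose nontrivial elements $g_j\in F_{p_j}\cap H$ with the following property: if $i<j$ and $p_i$ is adjacent to $p_j$, then $g_j$ stabilises every hyperplane in $\mc W(g_i)$.

Suppose that $g_1,\dots,g_{j-1}$ have been chosen. The non-abelian free group $F_{p_j}\cap H$ centralises $g_i$ whenever $i<j$ and $p_i$ is adjacent to $p_j$. By Lemma~\ref{axes}(1), it acts on the disjoint union of the corresponding sets $\mc W(g_i)$ through a virtually abelian group. This action has nontrivial kernel, and we take $g_j$ to be a nontrivial element of that kernel.

Finally, pick any hyperplane $\mf w_j\in\mc W(g_j)$ for each $j$. If $i<j$ and $p_i$ is adjacent to $p_j$, then $g_j$ stabilises $\mf w_i$. By Lemma~\ref{axes}(2), the hyperplanes $\mf w_i$ and $\mf w_j$ are transverse. So $p_j\mapsto\mf w_j$ is the required homomorphism.
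\end{proof}

\subsection{Asymptotic cones}

We now drop the group action on the target. Dimension takes over the role of equivariance.

\begin{prop}\label{cones}
Suppose that $G$ acts properly and cocompactly on a $\CAT$ square complex. Let $G_\omega$ be an asymptotic cone of $G$. If there is a homeomorphism $f$ from $G_\omega$ onto a closed median subalgebra $M$ of a product of complete $\R$--trees $T_1\times\dots\times T_n$, then $\chi(\Lambda)\leq n$.
\end{prop}
\begin{proof}
With the restriction of the $\ell_1$--metric, $M$ is a complete median metric space. It is path-connected, because $G_\omega$ is geodesic.

\smallskip
{\bf Claim.} \emph{The rank of $M$ is at most $2$.}

\smallskip
\emph{Proof of Claim.}
Suppose that $M$ has a subalgebra $C\cong\{0,1\}^3$. Let $x$ and $y$ be opposite corners of $C$, and let $x_1,x_2,x_3$ be the corners adjacent to $x$. By Lemma~\ref{rectangle}, each coordinate map $C\to T_i$ factors through one of the three projections $C\to\{0,1\}$.

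Let $I_j$ be the set of points of $M$ lying between $x$ and $x_j$. It is the image of $M$ under the continuous map $m(x,x_j,\cdot)$, so it is path-connected and contains an arc. Each coordinate is non-constant on at most one of the sets $I_j$. Consider the continuous map
\[ I_1\times I_2\times I_3\to M, \qquad (z_1,z_2,z_3)\mapsto m\big(m(z_1,z_2,y),z_3,y\big). \]
In any coordinate that is non-constant on $I_j$, the point $y$ agrees with $x_j$, and the two points $z_l$ with $l\neq j$ agree with $x$. So the image point agrees with $z_j$ in that coordinate. It follows that the map is injective.

Hence $M$ contains a topological copy of $[0,1]^3$. As $G_\omega$ is homeomorphic to an asymptotic cone of a $\CAT$ square complex, this contradicts Theorem~\ref{Bowditch}(1).
\hfill$\blacksquare$

\smallskip
By homogeneity, we can assume that $G_\omega$ is based at the point $o$ given by the identity of $G$. Each subgroup $F_p$ is undistorted, so its asymptotic cone $\mc T_p$ is a complete furry $\R$--tree that embeds in $G_\omega$ and contains $o$. Write $f=(f_1,\dots,f_n)$. Since $f$ is injective, we can colour $p$ with an index $i$ such that $f_i$ is non-constant on $\mc T_p$.

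Let $p$ and $q$ be adjacent. The inclusion $F_p\times F_q\to G$ induces a bi-Lipschitz embedding $\mc T_p\times\mc T_q\to G_\omega$. It has closed image, and it restricts to the above embeddings on $\mc T_p\times\{o\}$ and $\{o\}\times\mc T_q$. In particular, $M$ contains a disc, so its rank is exactly $2$. Theorem~\ref{Bowditch}(2) now shows that the composition $\mc T_p\times\mc T_q\to M$ is a median morphism.

If $p$ has colour $i$, then $f_i(t,o)\neq f_i(o,o)$ for some $t\in\mc T_p$. By Lemma~\ref{rectangle}, the map $f_i$ is constant on $\{o\}\times\mc T_q$. So $q$ does not have colour $i$, and we have properly coloured $\Lambda$ with $n$ colours.
\end{proof}

\subsection{Actions on hyperbolic spaces}

We will use the following standard fact. If a group acts on a geodesic hyperbolic space fixing a point at infinity, then its stable translation length function is the absolute value of a homogeneous quasimorphism, the Busemann quasicharacter \cite[Section~3]{CCMT}. In particular, stable translation lengths of commutators are bounded.

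\begin{prop}\label{actions}
Suppose that a finite-index subgroup $H\leq G$ acts by isometries on geodesic hyperbolic spaces $Y_1,\dots,Y_n$, and that the orbit maps $H\to Y_1\times\dots\times Y_n$ are quasi-isometric embeddings. Then $\chi(\Lambda)\leq n$.
\end{prop}
\begin{proof}
Write $\|g\|_i$ for the stable translation length of $g\in H$ on $Y_i$. For a vertex $p$, let $x,y$ be two elements of a free basis of $F_p\cap H$. The stable word length of $[x^k,y^k]$ in this free group is $4k$. Since $F_p\cap H$ is undistorted, the sum $\sum_i\|[x^k,y^k]\|_i$ diverges with $k$. So we can colour $p$ with an index $i$ such that $\|\cdot\|_i$ is unbounded on commutators of elements of $F_p\cap H$.

If $p$ has colour $i$, then $F_p\cap H$ contains an element $g$ that is loxodromic on $Y_i$. If $q$ is adjacent to $p$, the group $F_q\cap H$ centralises $g$, so it fixes the attracting point of $g$ in $\partial Y_i$. By the fact recalled above, $q$ does not have colour $i$.
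\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{group intro}]
Let $G=\pi_1(X)$ be the group from Section~\ref{group sect}. By Proposition~\ref{family exists} and Theorem~\ref{complex intro}, it contains a $\Lambda$--family with $\chi(\Lambda)$ infinite. Items~(1), (2) and~(4) follow from Propositions~\ref{cubulations}, \ref{cones} and~\ref{actions}, respectively.

For Item~(3), suppose that $f\colon G\to Y_1\times\dots\times Y_n$ is a quasi-isometric embedding with quasi-submedian image, where the $Y_i$ are hyperbolic. Passing to asymptotic cones, we get a bi-Lipschitz embedding of $G_\omega$ in a product of $n$ complete $\R$--trees. Its image is closed, because $G_\omega$ is complete. The median of the product of trees is the ultralimit of the coarse median of $Y_1\times\dots\times Y_n$, so the image is also a median subalgebra. This contradicts Item~(2).
\end{proof}

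\begin{proof}[Proof of Corollary~\ref{qi intro}]
The vertex set of a finitely colourable $\CAT$ cube complex embeds isometrically in a finite product of trees, and its image is a median subalgebra. A colourable hierarchically hyperbolic group has a quasi-median quasi-isometric embedding in a finite product of hyperbolic spaces \cite{HP}, and its image is quasi-submedian. In either case, precomposing with a quasi-isometry from $G$ would contradict Theorem~\ref{group intro}(3).
\end{proof}

\end{document}
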